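# Dominable algebraic surfaces and the Oka property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buzzard and Lu classified the algebraic surfaces dominable by $\mathbb C^2$, apart from certain surfaces of Kodaira dimension zero and certain rational surfaces without logarithmic 1-forms. We prove that a smooth quasi-projective surface is dominable if and only if it is Oka, if and only if it is special in Campana's sense. The only surfaces we leave out come from singular K3 surfaces with no genus one curve in their smooth locus. In particular, the classification is complete for smooth loci of affine surfaces. The geometric input consists of two Bogomolov–Mumford theorems for curves that avoid Du Val singularities.

## 1. Introduction

Throughout, $X$ is a smooth connected complex quasi-projective surface. Its logarithmic Kodaira dimension is $\bar\kappa$ and its logarithmic irregularity is $\bar q$. Morphisms are algebraic.

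The surface $X$ is *dominable* if some holomorphic map $\mathbb C^2\to X$ has rank two somewhere. It is *Oka* if, for every $n$, holomorphic maps to $X$ defined near compact convex subsets of $\mathbb C^n$ can be approximated by entire maps.

### Previous results

For $\bar\kappa<2$, Buzzard and Lu [BL] proved that dominability is equivalent to the existence of a Zariski dense entire curve in these cases:

- $X$ is projective and is not birational to a non-elliptic, non-Kummer K3 surface;
- $\bar\kappa=1$, or $\bar q>0$;
- $\bar\kappa=-\infty$ and the boundary is connected;
- $\bar\kappa=0$, $X$ is affine, and the boundary has an irrational component.

Campana and Winkelmann [CW, §6] constructed dense entire curves in the smooth loci of certain singular rational surfaces.

In 2026, Xie and Zhao [XZ] found the first Oka K3 surfaces, and OpenAI [O] proved that every smooth K3 surface is Oka. This settles the projective exception of [BL]. Building on [O], An, Du, Guo, Wang and Xie [A1] proved a local criterion for the Oka property. They showed that rationally connected projective manifolds are Oka [A1], as are torus fibrations with a section over an Oka curve [A2]. Open surfaces known to be Oka include the complement of a smooth plane cubic [X], and $\bar X\setminus D$ for a simple normal crossing pair with $-(K_{\bar X}+D)$ ample [A2, Theorem 8.5].

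To my knowledge, the non-compact cases omitted in [BL] have not been classified.

### New results

A *fibration* is a dominant morphism $f:X\to C$ to a smooth projective curve, with connected general fibre. Let $m_f(c)$ be the least multiplicity of a component of $f^*c$, and put $m_f(c)=\infty$ if the fibre is empty. Set
$$\chi(f)=2-2g(C)-\sum_{c\in C}\Bigl(1-\frac1{m_f(c)}\Bigr).$$
Following Campana [Ca], call $X$ *special* if $\bar\kappa(X)<2$ and $\chi(f)\ge0$ for every fibration $f$.

A *Calabi–Yau pair* $(S,B)$ consists of a projective surface $S$ with at most Du Val singularities and a reduced, possibly empty, curve $B\subset S^{\rm reg}$ with at most nodes, such that $K_S+B\sim0$. The pair *covers* $X$ if there is a dominant morphism $S^{\rm reg}\setminus(B\cup F)\to X$ for some finite set $F$. Every surface with $\bar\kappa=0$ is covered by such a pair (Lemma 2.3).

Call $X$ *exceptional* if $\bar\kappa(X)=0$ and, for every Calabi–Yau pair covering $X$, we have $B=0$ and $S$ is a singular K3 surface whose smooth locus contains no complete curve of geometric genus one.

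**Theorem 1.** *If $X$ is not exceptional, the following are equivalent.*

*(a) $X$ is Oka.*

*(b) There is a surjective holomorphic map $\mathbb C^2\to X$.*

*(c) $X$ is dominable.*

*(d) $\bar\kappa(X)<2$ and $X$ contains a Zariski dense entire curve.*

*(e) $X$ is special.*

*For $\bar\kappa=-\infty$, these conditions fail exactly when $X$ has a fibration with general fibre $\mathbb P^1$ or $\mathbb C$ and $\chi<0$. For $\bar\kappa=0$ they always hold. For $\bar\kappa=1$ they hold exactly when the Iitaka fibration has $\chi\ge0$.*

*The surface $X$ is not exceptional if $\bar\kappa\neq0$, if $\bar q>0$, if $X$ is projective, or if $X$ has a nonconstant holomorphic function.*

Thus the theorem contains every case listed above from [BL], and strengthens dominability to the Oka property. It removes all restrictions when $\bar\kappa=-\infty$, and when $\bar\kappa=0$ and the log minimal model has nonempty boundary. It applies to the complement of every plane curve and to the smooth locus of every affine surface.

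The next two theorems are the new geometric results.

**Theorem 2.** *If $(S,B)$ is a Calabi–Yau pair with $B\ne0$, there are a smooth curve $T$ and a dominant morphism $T\times\mathbb C^*\to S^{\rm reg}\setminus B$.*

For smooth $S$ this is classical. The difficulty is to avoid the singular points. For example, Theorems 1 and 2 show that $\{z^2=x^3+y^5(1-y)\}\setminus\{0\}$ is Oka.

**Theorem 3.** *Let $(S,H)$ be a polarized K3 surface with Du Val singularities of total Milnor number $r\le17$, $r\neq16$. For all $t$ in a dense open subset of the local space of equisingular deformations of $(S,H)$, the smooth locus $S_t^{\rm reg}$ contains a complete curve of geometric genus one. For these $t$ and every finite set $F$, the surface $S_t^{\rm reg}\setminus F$ is Oka.*

The first assertion fails for $r=16$, because of the Kummer surfaces of simple abelian surfaces. Their smooth loci are nevertheless not exceptional.

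I do not know whether exceptional surfaces exist, and I prove nothing about them. The Oka conclusions rely on the criterion of [A1]. Theorem 2 and the first assertion of Theorem 3 do not.

## 2. Preliminaries

Call $v\in T_xX$ *complete* if there are a neighbourhood $U$ of $x$ and a holomorphic map $h:U\times\mathbb C\to X$ with $h(y,0)=y$ and $\partial_wh(x,0)=v$. Consider the condition

$(*)$ *Outside a proper algebraic subset of $X$, every tangent space is spanned by complete vectors.*

Besides standard surface theory and deformation theory, we use the following results.

**(Q1)** Condition $(*)$ implies that $X$ is Oka [A1, Lemma 2.1 and Theorem 1.9].

**(Q2)** If $\bar\kappa(X)=-\infty$, there is a dominant morphism $T\times\mathbb C\to X$ with $T$ a curve. If $S$ is a projective surface with quotient singularities and $-K_S$ is ample, then two general points of $S$ lie on a complete rational curve contained in $S^{\rm reg}$ [KMc].

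**(Q3)** Every smooth projective K3 surface contains an integral curve of geometric genus one. Each such curve moves, within its linear system, in a one-dimensional algebraic family of integral curves of geometric genus one [CG, DS].

**(Q4)** The complement of a finite set in an abelian surface is Oka [Fo1, §5.6], by the tameness result [BL, Proposition 4.1]. If $X$ is Oka, there is a holomorphic map $\mathbb C^2\to X$ that is locally biholomorphic at some preimage of each point of $X$ [Fo2].

**(Q5)** A dominable surface has $\bar\kappa<2$ ([Sa]; see [BL, §2]). A surface with $\bar\kappa=0$ is special [Ca].

**Lemma 2.1.** *If a holomorphic map $\Phi:\mathbb C^2\to X$ is locally biholomorphic at $a$, every tangent vector at $\Phi(a)$ is complete. If $e:X'\to X$ is a dominant morphism of surfaces and $X'$ satisfies $(*)$, so does $X$.*

*Proof.* For the first assertion, use $h(y,w)=\Phi(\Phi^{-1}(y)+wv)$ with a local inverse of $\Phi$. For the second, a general point of $X$ has a preimage where $e$ is étale and complete vectors span. Use $h(y,w)=e(h'(e^{-1}(y),w))$. ∎

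**Lemma 2.2.** *If $\chi(f)<0$, every entire curve in $X$ lies in a fibre of $f$. If $X$ is special and $X'\to X$ is a sequence of point blow-ups, every fibration $f'$ on $X'$ has $\chi(f')\ge0$.*

*Proof.* If $\chi(f)<0$, the curve $C$ carries a hyperbolic metric with cone angles $2\pi/m_f(c)$, and cusps where $m_f=\infty$. Let $\gamma$ be an entire curve. The map $f\circ\gamma$ takes each value $c$ with multiplicity at least $m_f(c)$. So the metric pulls back to a continuous pseudometric on $\mathbb C$, of curvature $-1$ where it is positive. It vanishes by the Ahlfors–Schwarz lemma.

If $f'$ is nonconstant on an exceptional curve, the first assertion gives $\chi(f')\ge0$. Otherwise $f'$ descends to $X$, and blowing up does not change the least multiplicity of a fibre. ∎

Call a smooth curve *parabolic* if it is $\mathbb P^1$, $\mathbb C$, $\mathbb C^*$ or an elliptic curve.

**Lemma 2.3.** *If $\bar\kappa(X)=1$, the Iitaka fibration is a morphism on $X$ with parabolic general fibre. If $\bar\kappa(X)=0$, a Calabi–Yau pair covers $X$. When $X$ is projective, this pair can be taken with $S$ smooth.*

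*Proof.* Let $(\bar X,D)$ be a simple normal crossing compactification. The log minimal model program and abundance [Fu, KM] give a birational morphism to a dlt pair $(S_0,B_0)$ with $K_{S_0}+B_0$ semiample. The complement of a finite set in $S_0^{\rm reg}\setminus B_0$ is an open subset of $X$. The assertion for $\bar\kappa=1$ follows by adjunction.

If $\bar\kappa=0$, then $K_{S_0}+B_0$ is torsion. Let $(S,B)$ be the associated cyclic cover. It is étale over $S_0^{\rm reg}$, and $K_S+B\sim0$. Near a singular point of $S$ the pair is plt [KM, Proposition 5.20]. The exceptional discrepancies there are integers, so they are nonnegative.

On the minimal resolution, $K_{\tilde S}+\tilde B$ is relatively nef, where $\tilde B$ is the strict transform. By the negativity lemma the discrepancies on this resolution vanish. Hence $K_{\tilde S}\cdot E=\tilde B\cdot E=0$ for every exceptional curve $E$. So the singularities are Du Val and lie off $B$. Finally, $B$ is nodal because the pair is log canonical. ∎

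## 3. Surfaces swept by parabolic curves

Let $f:X\to C$ be a fibration with parabolic general fibre. If this fibre is $\mathbb P^1$, delete the closure of a rational section, which exists by Tsen's theorem. This does not change $m_f$.

Extend $f$ to a compactification $(\bar X,D)$. Put $k=2$ if the general fibre is $\mathbb C$, and $k=1$ otherwise. The bundle $T_{\bar X/C}(-kD)$ is trivial on general fibres. Hence there is a cofinite set $C^\circ\subset C$ with the following properties:

- $X^\circ=f^{-1}(C^\circ)$ is a differentiable fibre bundle over $C^\circ$;
- $X^\circ$ carries a complete algebraic vertical vector field $V$ without zeros;
- the flow $\varphi_w$ of $V$ is transitive on each fibre.

The next proposition refines the constructions of [BL, §§3 and 5].

**Proposition 3.1.** *If $f$ has parabolic general fibre and $\chi(f)\ge0$, then $X$ satisfies $(*)$.*

*Proof.* There is a holomorphic map $u:\mathbb C\to C$ with cofinite image whose local degree at every $z$ is $m_f(u(z))$. If $C=\mathbb P^1$ and $m_f>1$ at no more than two points, take $u=\exp$ in a suitable coordinate. Otherwise take the universal orbifold covering. Its source is $\mathbb C$ or $\mathbb P^1$, and in the second case we restrict it to $\mathbb C$. Let $Z=u^{-1}(C\setminus C^\circ)$, a closed discrete set.

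*A smooth lift of $u$.* For $a\in Z$, put $m=m_f(u(a))$ and choose a general point $x_a$ on a component of multiplicity $m$ of the fibre over $u(a)$. In suitable coordinates $(x,y)$ at $x_a$ and $\zeta$ at $a$, we have $f=x^m$ and $u=\zeta^m$. Thus $\zeta\mapsto(\zeta,0)$ lifts $u$ on a small closed disc about $a$. Choose these discs disjoint and locally finite, and let $\Sigma$ be the complement of their interiors.

The fibres over $C^\circ$ are connected and have abelian fundamental group. So the only obstruction to extending the lifts over $\Sigma$ lies in $H^2(\Sigma,\partial\Sigma;\pi_1(\text{fibre}))$, with local coefficients. This group vanishes because $\Sigma$ is connected and non-compact. We obtain a smooth map $s:\mathbb C\to X$ with $f\circ s=u$ that equals the chosen lifts near $Z$.

*The flow near $Z$.* Near $x_a$ we have $V=x^{-k_a}b(x,y)\partial_y$, with $b$ holomorphic and $k_a\geq 0$. Choose an entire function $h$ with zero set $Z$ and $\operatorname{ord}_ah>k_a$. Define
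$$\Psi(z,w)=\varphi_{h(z)w}(s(z))\quad(z\notin Z),\qquad\Psi(a,w)=x_a\quad(a\in Z).$$
Near $a$ we have $\Psi=(\zeta,y)$, where
$$\partial_wy=h(\zeta)\zeta^{-k_a}b(\zeta,y),\qquad y|_{w=0}=0.$$
The right side is holomorphic and vanishes at $\zeta=0$. So for each $R$ there is $\epsilon>0$ such that the solution is holomorphic on $\{|\zeta|<\epsilon,\ |w|<R\}$. Hence $\Psi$ is holomorphic near $Z\times\mathbb C$.

*Correction to a holomorphic map.* Since $f\circ s$ is holomorphic, $\partial s/\partial\bar z=\alpha h\,V(s)$ off $Z$, where $\alpha$ is smooth and vanishes near $Z$. Solve $\partial\beta/\partial\bar z=-\alpha$ on $\mathbb C$, and put
$$\Phi(z,w)=\Psi(z,w+\beta(z)).$$
The flow is holomorphic and preserves $V$. Therefore, off $Z\times\mathbb C$,
$$\partial_{\bar z}\Phi=h\,(\partial_{\bar z}\beta+\alpha)\,V(\Phi)=0.$$
Near $Z$ the function $\beta$ is holomorphic. Thus $\Phi$ is entire.

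On $(\mathbb C\setminus Z)\times\mathbb C$ the map $\Phi$ is locally biholomorphic, and its image is the Zariski open set $f^{-1}(C^\circ\cap u(\mathbb C))$. Apply Lemma 2.1. ∎

Say that $X$ is *swept* if there are a surface $Y$, a fibration $p$ on $Y$ with parabolic general fibre, and a dominant morphism $e:Y\to X$.

**Proposition 3.2.** *A swept special surface satisfies $(*)$.*

*Proof.* Shrink $Y$ so that it carries a complete vertical field $V$ as above. Choose a dense Zariski open set $U\subset X$ over which $e$ is finite and étale. For $x\in U$, all the vectors $de_y(V_y)$ with $y\in e^{-1}(x)$ are complete. The set of $x$ at which they span $T_xX$ is Zariski open. If it is nonempty, we are done.

Otherwise these vectors define a line field on $U$. Take a nonconstant rational function $\tau$ on the base of $p$. The elementary symmetric functions of the values of $\tau\circ p$ on $e^{-1}(x)$ are rational functions of $x$. They are constant along the line field, and at least one is nonconstant. Resolving that function and taking the Stein factorization gives a fibration $f'$ on a blow-up $X'$ of $X$.

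The lift $Y\dashrightarrow X'$ is defined outside a finite set, and it sends general fibres of $p$ nontrivially into fibres of $f'$. Hence the general fibre of $f'$ is parabolic. By Lemma 2.2, $\chi(f')\ge0$. Now apply Proposition 3.1 and Lemma 2.1. ∎

**Lemma 3.3.** *If $X$ is swept and $\bar\kappa(X)\ge0$, then $X\setminus F$ is swept for every finite set $F$.*

*Proof.* Pull back a nonzero logarithmic pluricanonical form by $e$. The result vanishes wherever $e$ is not étale. The log canonical bundle of $Y$ has degree at most zero on the closure of a general fibre of $p$, so the form has no zero on that fibre. Thus $e$ is étale along general fibres, and $e^{-1}(F)$ lies in finitely many fibres. Delete them. ∎

## 4. Proof of Theorem 2

Let $\omega$ be a rational 2-form on $S$ with divisor $-B$.

**Lemma 4.1.** *Let $W$ be a smooth variety and $\Pi\subset\mathbb P^1$ a finite set. Let $e:W\times(\mathbb P^1\setminus\Pi)\to S\setminus B$ be a dominant morphism, nonconstant on general fibres over $W$. Then $|\Pi|\ge2$. If $|\Pi|=2$, then $e^*\omega$ has no zero on $\{w\}\times(\mathbb P^1\setminus\Pi)$ for general $w$.*

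*Proof.* On a log resolution of $(S,B)$, the form $\omega$ is regular except for logarithmic poles over $B$. The lift of $e$ to this resolution is defined on $W\times\mathbb P^1$ outside codimension two. So $e^*\omega$ is regular except for at most simple poles along $W\times\Pi$.

For general $w$, dominance gives $v\in T_wW$ such that the 1-form $(\iota_ve^*\omega)|_{\{w\}\times\mathbb P^1}$ is nonzero. Its divisor has degree $-2$, which proves both assertions. ∎

### Step 1. Reduction to ample $B$

Run the $K_S$-minimal model program. Suppose $\psi:S\to S_1$ contracts a curve $\Gamma$ to a point $p$, and put $B_1=\psi_*B$. We have $K_S=\psi^*K_{S_1}+a\Gamma$ with $a>0$. So $S_1$ is terminal at $p$, hence smooth there. Also $p\in B_1$, since otherwise $\omega$ would vanish along $\Gamma$.

The pair $(S_1,B_1)$ is crepant to $(S,B)$, so it is log canonical and $B_1$ is nodal. It is therefore a Calabi–Yau pair with $B_1\ne0$. Moreover $S_1^{\rm reg}\setminus B_1$ is an open subset of $S^{\rm reg}\setminus B$.

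Since $K_S\sim-B$ is not pseudoeffective, we may thus assume that $S$ is a Mori fibre space. If its base is a curve, the general fibre is a $\mathbb P^1$ in $S^{\rm reg}$ meeting $B$ twice, and a base change proves the theorem. So assume that $B\sim-K_S$ is ample.

The plan is to start with rational curves in $S^{\rm reg}$ and force their intersections with $B$ to collide.

### Step 2. A complete family of curves

By (Q2), there is a free map $\mathbb P^1\to S^{\rm reg}$ that is birational onto its image. Its $B$-degree $d$ is at least $2$. The component of $\operatorname{Mor}(\mathbb P^1,S^{\rm reg})$ containing it has dimension $d+2$. The maps with the same image cycle form a single $\mathrm{PGL}_2$-orbit. So the image cycles depend on at least $d-1$ parameters.

Take the closure of this family in the space of genus zero stable maps to $S$ without marked points [FP], and pass to a finite cover. We obtain an irreducible normal projective variety $M$ and a family of stable maps
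$$\pi:\mathcal C\to M,\qquad e:\mathcal C\to S.$$
Each fibre $C_m$ is a tree of smooth rational curves. The general fibre is irreducible and maps into $S^{\rm reg}$. The cycle map $\zeta:M\to\operatorname{Chow}(S)$ satisfies $\dim\zeta(M)\ge d-1$.

Put $B_m=C_m\cap e^{-1}(B)$, which is nonempty, and let $n(m)$ be its number of connected components. The function $n$ is constructible, by Stein factorization, and $n\le d$ at general points.

**Claim A.** *Every neighbourhood of a connected component $K$ of $B_m$ meets $B_{m'}$ for all $m'$ near $m$.*

Embed the affine surface $S\setminus B$ as a closed subvariety of $\mathbb C^N$, and put $|e|=\infty$ on $e^{-1}(B)$. Take an arbitrarily small open neighbourhood $\Omega\subset\mathcal C$ of $K$ with $\partial\Omega\cap B_m=\emptyset$. There is $c$ such that $|e|\le c$ on $\partial\Omega\cap C_{m'}$ for all $m'$ near $m$.

Suppose $B_{m'}\cap\Omega=\emptyset$. Then the connected curve $C_{m'}$ is not contained in $\Omega$, and the maximum principle gives $|e|\le c$ on $\Omega\cap C_{m'}$. But $\pi$ is flat, hence open. So for $m'$ near $m$, the fibre $C_{m'}$ meets the neighbourhood $\Omega\cap\{|e|>c\}$ of $K$. This proves Claim A.

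It follows that $n$ is lower semicontinuous. The sets $M_k=\{n\le k\}$ are therefore Zariski closed, and $M_d=M$.

We will use the following observation twice. Let $R$ be a component of $C_m$ not contained in $B_m$. Since $C_m$ is a tree, there is a retraction $\rho_R:C_m\to R$ collapsing all other components. The set $\rho_R(B_m)$ is finite, so
$$\rho_R\text{ maps each connected component of }B_m\text{ to a single point.}\tag{1}$$

### Step 3. Forcing collisions

**Claim B.** *The function $n$ is nonconstant on every complete irreducible curve $T\subset M$ on which $\zeta$ is nonconstant.*

Suppose $n\equiv k$ on $T$. Choose disjoint neighbourhoods of the $k$ components of $B_m$. By Claim A and properness, for $m'\in T$ near $m$, each of them contains exactly one component of $B_{m'}$. So the components form a finite covering space of $T$.

After normalization and a finite base change, we may therefore assume that $e^{-1}(B)\subset\mathcal C_T$ is a disjoint union of closed sets $\Sigma_1,\dots,\Sigma_k$, each with connected fibres over $T$. We may also assume that every irreducible component of $\mathcal C_T$ has irreducible general fibre.

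Since $\zeta$ is nonconstant, some component $\mathcal R$ of $\mathcal C_T$ maps onto $S$. The preimage of an ample divisor under a surjective morphism of irreducible projective surfaces is connected. So $\mathcal R\cap e^{-1}(B)$ lies in a single $\Sigma_i$. By (1), the general fibre of $\mathcal R$ meets $e^{-1}(B)$ in at most one point. Over an open subset $T^\circ$ of $T$ this gives a dominant morphism $T^\circ\times\mathbb C\to S\setminus B$, contrary to Lemma 4.1. This proves Claim B.

We now show by descending induction that
$$\dim\zeta(M_k)\ge k-1\qquad(2\le k\le d).$$
This holds for $k=d$. Suppose it holds for some $k\ge3$, but $\dim\zeta(M_{k-1})\le k-3$. Cutting by general hyperplanes gives a complete irreducible curve in $\zeta(M_k)$ disjoint from $\zeta(M_{k-1})$. It is the image of a complete irreducible curve in $M_k$, on which $n\equiv k$. This contradicts Claim B.

In particular $\dim\zeta(M_2)\ge1$. As $M_2$ is complete, the curves it parametrizes cover $S$.

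### Step 4. Extracting copies of $\mathbb C^*$

Let $x\in S\setminus B$. Choose $m\in M_2$ and a non-contracted component $R\subset C_m$ with $x\in e(R)$. By (1), we can identify $R$ with $\mathbb P^1$ so that $\rho_R(B_m)\subset\{0,\infty\}$.

By stability, every subtree attached to $R$ contains a non-contracted component. That component meets $B_m$, because $B$ is ample. Hence all nodes of $C_m$ on $R$ lie in $\{0,\infty\}$.

Thus $g=e|_R$ maps $\mathbb C^*$ into $S\setminus B$, and $\pi$ is smooth along this $\mathbb C^*$. It follows that, locally on $\mathbb C^*$, the map $g$ is a uniform limit of holomorphic discs in $S^{\rm reg}$.

A singular point of $S$ has a neighbourhood $\mathbb B/G$, where $\mathbb B\subset\mathbb C^2$ is a ball and $G\subset SU(2)$ acts freely off the origin. Discs in $(\mathbb B\setminus0)/G$ lift to $\mathbb B$. By Montel's theorem,
$$g|_{\mathbb C^*}\text{ lifts locally to the charts }\mathbb B\to\mathbb B/G.\tag{2}$$

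### Step 5. Avoiding the singularities

The maps $g$ of Step 4 have degree at most $d$, and their images cover $S\setminus B$. Take a suitable component of their Zariski closure in $\operatorname{Mor}(\mathbb P^1,S)$ and shrink it. This gives a smooth variety $W$ and a dominant morphism
$$e:W\times\mathbb C^*\to S\setminus B,$$
nonconstant on fibres, such that (2) holds for a Zariski dense set of members.

Let $\Sigma$ be the reduced preimage of $\operatorname{Sing}S$. Shrinking $W$ again, we may assume that $\Sigma$ is finite and étale over $W$, and that the conclusion of Lemma 4.1 holds for every $w\in W$.

Suppose $\Sigma\neq\emptyset$. Take a point of $\Sigma$ over a member $w$ satisfying (2). In a small polydisc about it, the fundamental group of the complement of $\Sigma$ is generated by a loop in the fibre over $w$. By (2), the image of this loop lifts to a closed loop in $\mathbb B\setminus0$. So $e$ lifts off $\Sigma$ to a map $\tilde e$ into $\mathbb B$.

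By Riemann's theorem $\tilde e$ extends across $\Sigma$, and it sends $\Sigma$ to $0$. Hence $d\tilde e$ has rank at most one along $\Sigma$. Since $\omega$ lifts to a holomorphic form on $\mathbb B$, the form $e^*\omega$ vanishes along $\Sigma$. This contradicts Lemma 4.1.

So $e$ takes values in $S^{\rm reg}\setminus B$. Restricting it to a suitable curve in $W$ proves Theorem 2. ∎

## 5. Proof of Theorem 1

The implication (a)⇒(b) is (Q4), and (b)⇒(c) is Sard's theorem. For (c)⇒(d), use (Q5) and compose a dominating map with a dense entire curve in $\mathbb C^2$. The implication (d)⇒(e) is Lemma 2.2.

Assume (e). By (Q1) it suffices to prove $(*)$, and by Proposition 3.2 this holds whenever $X$ is swept. If $\bar\kappa=-\infty$, then $X$ is swept by (Q2). If $\bar\kappa=1$, it is swept by Lemma 2.3.

Let $\bar\kappa=0$. In a Calabi–Yau pair with $B=0$, the minimal resolution of $S$ is abelian or K3. Since $X$ is not exceptional, Lemma 2.3 and (Q3) give a covering pair $(S,B)$, with finite set $F$, of one of three kinds.

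1. *$B\neq0$.* By Theorem 2 and Lemma 3.3, $S^{\rm reg}\setminus(B\cup F)$ is swept. Hence so is $X$.
2. *$S$ is K3 and $S^{\rm reg}$ contains a complete curve of geometric genus one.* By (Q3), this curve moves on the minimal resolution. The members of the family are integral and have intersection number zero with the exceptional curves, so they miss those curves. Normalizing the family shows that $S^{\rm reg}$ is swept. By Lemma 3.3, so is $S^{\rm reg}\setminus F$, and hence so is $X$.
3. *$S$ is abelian.* By (Q4) and Lemma 2.1, both $S\setminus F$ and $X$ satisfy $(*)$.

This proves the equivalence.

The description for $\bar\kappa=0$ follows from (Q5), and that for $\bar\kappa=1$ from Proposition 3.1. Suppose $\bar\kappa=-\infty$ and $\chi(f)<0$. By Lemma 2.2, the images of $\mathbb C$ given by (Q2) lie in fibres of $f$. So the general fibre is $\mathbb P^1$ or $\mathbb C$.

Finally, let $X$ be exceptional. By Lemma 2.3, $X$ is not projective, and it is dominated by $S^{\rm reg}\setminus F$ for a singular K3 surface $S$. Holomorphic functions on $S^{\rm reg}\setminus F$ extend to $S$, so they are constant. The boundary of $S^{\rm reg}\setminus F$ has negative definite intersection matrix, so logarithmic 1-forms on it have no residues. They vanish because a K3 surface has no holomorphic 1-forms. Hence $X$ has only constant holomorphic functions and $\bar q(X)=0$. ∎

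## 6. Proof of Theorem 3

We adapt the Bogomolov–Mumford deformation argument (see [Hu, Chapter 13]) to orbifolds. The use of chains of copies of a nodal curve comes from [BHT] and [LL].

Let $Y\to S$ be the minimal resolution and $\Lambda=H^2(Y,\mathbb Z)$. Let $R\subset\Lambda$ be spanned by the $r$ exceptional curves. The lattice $P=(R\oplus\mathbb ZH)^\perp$ has signature $(2,19-r)$.

Let $\mathcal S\to\Delta^+$ be the universal locally trivial deformation of $S$, with minimal resolutions $Y_t$ and periods $\sigma_t$. By [BW] and local Torelli, $\Delta^+$ is an open subset of the period domain of $R^\perp$, of dimension $20-r$. The polarized deformations form the smooth hypersurface $\Delta=\{\sigma_t\cdot H=0\}$. Shrink it so that $H$ stays ample on $S_t$.

The points $t_1\in\Delta$ whose period is orthogonal to no nonzero vector of $P$ are dense. It suffices to find a nonempty open set of good parameters in every neighbourhood $N\subset\Delta$ of such a point.

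### Step 1. Two elliptic fibrations

Fix $\nu\geq1$ with $\nu\Lambda\subset R\oplus\mathbb ZH\oplus P$. The hyperplanes orthogonal to vectors of $P$ of bounded square are locally finite in $\Delta$. After shrinking $N$, we may therefore assume that
$$y\in P\setminus0,\quad t\in N,\quad y\cdot\sigma_t=0\quad\Longrightarrow\quad -y^2>4\nu^4H^2.\tag{3}$$

The lattice $\mathbb ZH\oplus P$ is indefinite of rank $22-r\ge5$. By Meyer's theorem it is isotropic, so its rational isotropic vectors are dense among the real ones. There is a real vector in $P_{\mathbb R}$ of square $-H^2$ orthogonal to $\sigma_{t_1}$. Approximating it, we find $x\in P_{\mathbb Q}$ with $x^2=-H^2$ such that
$$N_x=\{t\in N:\sigma_t\cdot x=0\}$$
is nonempty. This set has dimension $18-r\ge1$. For almost every $t\in N_x$,
$$\operatorname{NS}(Y_t)_{\mathbb Q}=R_{\mathbb Q}\oplus\mathbb QH\oplus\mathbb Qx.$$

For these $t$, both isotropic classes $H\pm x$ are nef. Suppose not. Then one of them is negative on a $(-2)$-curve $\delta=\delta_R+bH+cx$. As $H$ is nef and $\delta_R^2\le0$, we get
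$$|c|>b\ge0,\qquad(c^2-b^2)H^2\le2.$$
Here $\nu b\in\mathbb Z$ and $y=\nu cx\in P$. The rational number $\nu cH^2$ has integral square $-y^2H^2$, so it is an integer. Hence $|c|-b\ge1/(\nu H^2)$, and so $|c|\le2\nu$. This gives $-y^2\le4\nu^4H^2$, contrary to (3).

Thus $H\pm x$ define elliptic fibrations $f^\pm$ on $Y_t$, and these descend to $S_t$. Their fibres on $S_t$ are irreducible, since $S_t$ has Picard number two.

### Step 2. A multiplicative fibre

We claim that for almost every $t\in N_x$, the fibration $f^-$ on $Y_t$ has a fibre of type $I_n$ with $n\ge1$.

Suppose instead that all its singular fibres are additive, and let $a$ be their number. Each fibre has exactly one non-exceptional component, so Euler numbers give $24=r+2a$. Thus $r$ is even, and by hypothesis $r\le14$.

By Shafarevich's finiteness theorem, only finitely many Jacobian elliptic fibrations over $\mathbb P^1$ have a given discriminant set and nonconstant $j$-invariant. The same holds for a given constant $j$-invariant. So those with $a$ singular fibres depend on at most $(a-3)+1$ moduli.

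The transcendental Hodge structure of $Y_t$ is rationally isometric to that of its Jacobian [Hu, Chapter 11]. Hence the periods in question lie in countably many families of dimension at most
$$a-2=10-r/2<18-r.$$
This proves the claim. Fix $t_0\in N_x$ as in Steps 1 and 2.

### Step 3. An immersed curve of arithmetic genus one

The $I_n$ fibre maps to a nodal rational curve $\Gamma\subset S_{t_0}$. At the node, the surface is $\{uv=\tau^n\}$ and $\Gamma=\{\tau=0\}$. An orbifold chart there is
$$(\xi,\eta)\mapsto(\xi^n,\eta^n,\xi\eta).$$
Normalize $\Gamma$ by $\mathbb P^1$, with $0$ and $\infty$ over the node, and precompose with $z\mapsto z^n$. Near $0$ and $\infty$ the resulting map lifts to embeddings onto the two coordinate axes of the chart. Form a chain of $k$ copies of this $\mathbb P^1$, gluing $\infty$ on each to $0$ on the next.

A general fibre $E$ of $f^+$ lies in $S_{t_0}^{\rm reg}$ and meets $\Gamma$ transversally. Take a connected étale cover of $E$ of degree $l$, and attach it to the chain at one point over $E\cap\Gamma$. We obtain a nodal curve $C$ of arithmetic genus one, whose dual graph is a tree. It comes with a map $C\to S_{t_0}$ that lifts locally to embeddings in orbifold charts.

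The classes of $E$ and $\Gamma$ are positive rational multiples of $H+x$ and $H-x$. Choose $k$ and $l$ so that the image cycle $lE+kn\Gamma$ has class proportional to $H$.

### Step 4. Deformation

Since the family is locally trivial, $\mathcal S$ is an orbifold whose charts are submersive over $\Delta^+$. Glue these charts along $C$, as for the tubular neighbourhood of an immersed submanifold. This gives a manifold $\mathcal W\supset C$ and a map $\mathcal W\to\mathcal S$ that is locally an orbifold chart. The fibres $W_t$ over $\Delta^+$ are smooth surfaces with trivial canonical bundle.

By adjunction, the normal bundle of $C$ in $W_{t_0}$ is $\omega_C$, and $h^0(\omega_C)=h^1(\omega_C)=1$. By the obstruction theory of embedded deformations (cf. [Ko, I.2]), the germ of the relative Douady space at $C$ is cut out in $\Delta^+\times\mathbb C$ by one equation. So it has dimension at least $20-r$.

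The image in $S_t$ of any deformation of $C$ has class a nonzero multiple of $H$, which forces $t\in\Delta$. The germ is therefore supported in $\Delta\times\mathbb C$. By dimension, its support is the whole germ of $\Delta\times\mathbb C$.

So for every $t\in\Delta$ near $t_0$, the surface $W_t$ contains uncountably many deformations of $C$. Each has one smooth elliptic component, and its other components are smooth rational curves. The rational components have self-intersection $-2$, so they are rigid and countable in number. Thus there are uncountably many distinct elliptic components, and uncountably many of them share a homology class. These have self-intersection zero, so they are pairwise disjoint.

Only countably many of them meet the discrete preimage of $\operatorname{Sing}S_t$. Only countably many map onto rational curves, because a K3 surface has countably many rational curves and $W_t\to S_t$ has discrete fibres. Any other one maps onto a complete curve of geometric genus one in $S_t^{\rm reg}$.

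For these $t$, the surface $S_t^{\rm reg}\setminus F$ has $\bar\kappa=0$ and is not exceptional. It is Oka by Theorem 1. ∎
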